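\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Quartic del Pezzo surfaces of Picard rank one]{Manin's conjecture for rational curves on quartic del Pezzo surfaces of Picard rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}

\newcommand{\aA}{\mathcal{A}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\tT}{\mathcal{T}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\ok}{\overline{k}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Aut}{Aut}
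\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ht}{Ht}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\begin{abstract}
We prove Manin's conjecture over $\mathbb{F}_q(t)$, with Peyre's constant, for every quartic del Pezzo surface of Picard rank one defined over a finite field $\mathbb{F}_q$ of odd order. No exceptional set is needed, and the rational points are equidistributed in the adelic points.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation}
Let $k=\mathbb{F}_q$ be a finite field of odd order, and let
\begin{align*}
X\subset \bP^4_k
\end{align*}
be a smooth complete intersection of two quadrics, i.e.\ a del Pezzo surface of degree four. We put $B=\bP^1_k$ and $K=k(B)$. A point $x\in X(K)$ is a morphism $x\colon B\to X$, and its anticanonical height is
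\begin{align*}
\Ht(x)=q^{\deg x}, \quad \deg x=\deg x^{\ast}\oO_X(1).
\end{align*}
Manin's conjecture~\cite{FMT}, \cite{BM} predicts the growth of the number of points of given height, and Peyre~\cite{Pey1} predicts the leading constant. The function field version is formulated in~\cite{Pey2}, \cite{Bou}.

Few smooth quartic del Pezzo surfaces are known to satisfy the conjecture. De la Bret\`eche and Browning~\cite{BB} proved it for one surface over $\mathbb{Q}$, which has a conic fibration. Over $K$, Das, Lehmann, Tanimoto and Tosteson~\cite{DLTT} treated split surfaces, for classes staying $\epsilon$-away from certain walls in the nef cone and for $q^{\epsilon}>2^{32}$. Tanimoto~\cite{Tan} treated surfaces of Picard rank two which are blow-ups of non-split quadrics. Upper bounds for more general surfaces are given in~\cite{GH}, \cite{LG}.

These asymptotic formulas rely on a conic fibration or a contraction defined over the ground field. A surface with
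\begin{align}\label{rankone}
\mathrm{rank}\, \Pic(X)=1
\end{align}
has neither, and it is not rational. To our knowledge, the literature contains no asymptotic formula for a smooth del Pezzo surface of degree at most four and Picard rank one over any global field. In this paper we prove the conjecture for all $X$ as above satisfying (\ref{rankone}).

\subsection{Main result}
For a closed point $v$ of a curve over $k$, we write $k_v$ for its residue field and $q_v=\lvert k_v\rvert$. Let $\Lambda=\Pic(X_{\ok})$, with its Frobenius action $\Fr$. We set
\begin{align}\label{cX}
c(X)=\frac{q^2}{\det(1-q^{-1}\Fr|\Lambda)}
\prod_{v\in B}\det(1-q_v^{-1}\Fr^{\deg v}|\Lambda)\,
\frac{\lvert X(k_v)\rvert}{q_v^2}.
\end{align}
Condition (\ref{rankone}) gives $\Pic(X)=\mathbb{Z}K_X$, so $\deg x$ is always divisible by four. Let $\Mor_n$ be the set of $k$-morphisms $B\to X$ of degree $4n$.

\begin{thm}\label{main}
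Let $q$ be any odd prime power, and suppose that $X$ satisfies (\ref{rankone}). Then
\begin{align*}
\lvert \Mor_n\rvert \sim c(X)\, q^{4n} \quad (n\to\infty).
\end{align*}
For every finite closed subscheme $\Spec R\subset B$, the restrictions $x|_R$ with $x\in\Mor_n$ become equidistributed in $X(R)$ as $n\to\infty$.
\end{thm}

In terms of height zeta functions, this reads as follows.

\begin{cor}\label{cor:Peyre}
Let $\Ht'$ be the height attached to any continuous adelic metric on $-K_X$, and $\tau'$ the corresponding Tamagawa number of $X_K$. Then
\begin{align*}
\lim_{s\to 1+0}(s-1)\sum_{x\in X(K)}\Ht'(x)^{-s}
=\lvert H^1(k,\Lambda)\rvert\cdot\tau'.
\end{align*}
\end{cor}

The right hand side is Peyre's constant, since the factor coming from the effective cone is $1$.

\subsection{Strategy of the proof of Theorem~\ref{main}}
Over $\ok$, the surface $X$ is a moduli space of stable parabolic bundles on the line $C$ which parametrizes the quadrics through $X$ (cf.~\cite{Cas}). Under (\ref{rankone}) this description descends to an open embedding
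\begin{align*}
X\subset \fM
\end{align*}
into a stack of modules over a maximal order $\aA$ in a quaternion division algebra over $k(C)$. A morphism $B\to\fM$ is then a sheaf on the ruled surface $C\times B$, as in the study of rational curves on moduli of bundles~\cite{Cat}. Since $\aA$ has no zero divisors, such a sheaf is semistable with respect to both fiber classes, and there is no wall between them. So we may count it along the fibers of $C\times B\to C$, by the method of Yoshioka~\cite{Yos} and Mozgovoy~\cite{Moz}. The result is an exact product formula.

Two more things are needed to pass from $\fM$ to $X$:
\begin{itemize}
\item The restrictions of the sheaves to $C\times\Spec R$ must be equidistributed. The product formula does not show this.
\item To sieve out all the unstable fibers, we need this uniformly for $R=k_v$ with $\deg v$ up to $2\log_q n$.
\end{itemize}
We write the distribution of the restrictions as an average of periodic orbit measures on an adelic homogeneous space. We then use the effective form of Ratner's method due to Einsiedler, Margulis and Venkatesh~\cite{EMV}; see~\cite{EG}, \cite{MT} for related results in positive characteristic. Our ambient group grows with $R$, and the characteristic may be $3$, so we give the argument in full. Its main new step is a closing lemma which comes from a simple jumping line of the sheaf.

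\section{Preliminary}
From now on we fix $X$ satisfying (\ref{rankone}). All implied constants depend only on $X$. The cardinality of a groupoid is counted with the weights $1/\lvert\Aut\rvert$.

\subsection{Conic bundles}
Let $\Phi_s$, for $s=(s_0:s_1)\in C=\bP^1_k$, be the pencil of quadratic forms defining $X$. We recall some facts from~\cite{Reid}. The singular members form a reduced divisor $\Delta\subset C$ of degree five. Each contains two families of planes, and these form an \'etale double cover $\widetilde{\Delta}\to\Delta$. The Galois module $K_X^{\perp}\otimes\mathbb{Q}$ is the anti-invariant part of the permutation module on $\widetilde{\Delta}(\ok)$.

Let $k'/k$ be a finite extension. For a closed point $\omega\in\Delta_{k'}$, let $d_\omega$ be its degree over $k'$. Put $\eta_\omega=1$ if it splits in $\widetilde{\Delta}_{k'}$, and $\eta_\omega=-1$ otherwise. Then
\begin{align}\label{charpoly}
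\det(1-\xi\Fr_{k'}|\Lambda)=(1-\xi)\prod_{\omega\in\Delta_{k'}}(1-\eta_\omega\xi^{d_\omega}).
\end{align}
Thus (\ref{rankone}) says that all $\eta_\omega$ are $-1$ for $k'=k$. We denote by $d_1,\dots,d_r$ the degrees of the closed points of $\Delta$.

\begin{defi}
A marked conic bundle over a $k$-scheme $S$ is a conic bundle $Y\to C\times S$ with discriminant divisor $\Delta\times S$, together with an identification of the double cover of components of its singular fibers with $\widetilde{\Delta}\times S$.
\end{defi}

Over $\ok$, a section of $\widetilde{\Delta}\to\Delta$ selects a component in each singular fiber. Contracting these identifies marked conic bundles with $\bP^1$-bundles having a marked point in each of five fibers, i.e.\ with quasi-parabolic $\PGL_2$-bundles (see also~\cite{HH}). So they form a smooth stack of dimension two. It has two geometric components, distinguished by the parity of the degree, and changing the marking at one point of $\Delta(\ok)$ exchanges them.

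For a conic bundle $Y$ as above over a field, we set
\begin{align*}
\iota(Y)=\max\{0,\ -2-\min_\sigma\sigma^2\},
\end{align*}
where $\sigma$ runs over the geometric sections. We call $Y$ \textit{stable} if $\iota(Y)=0$. Two distinct sections satisfy $\sigma_1^2+\sigma_2^2\ge(\sigma_1-\sigma_2)^2\ge-5$. Hence an unstable $Y$ has a unique section with $\sigma^2\le-3$. This section is infinitesimally rigid, so it is defined over the ground field.

For $x\in X$, the form induced by $\Phi_s$ on $x^{\perp}/x$ defines a marked conic bundle $Y_x$. This is the hyperbolic reduction of the pencil (cf.~\cite{Kuz}). The next lemma is well known over $\mathbb{C}$ (cf.~\cite{Cas}).

\begin{lem}\label{lem:moduli}
The map $x\mapsto Y_x$ identifies $X$ with the stable locus in one component $\fM$ of the stack of marked conic bundles. Stable objects of either component have no non-trivial automorphisms. The point $x$ lies on a line of $X_{\ok}$ if and only if $Y_x$ has a geometric section with $\sigma^2=-2$.
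\end{lem}
\begin{proof}
Locally on $S$, a conic bundle with discriminant $\Delta$ is given by a quadratic form $W\to\oO_C(1)$, where $W$ has rank three and degree $-1$. These data are unique up to isomorphism and scaling. A section is an isotropic subbundle $N\cong\oO(-a)$ of $W$, and its normal bundle $N^{\vee}\otimes N^{\perp}/N$ has degree $a-2$. A line subbundle of positive degree is automatically isotropic. So stability is equivalent to $W\cong\oO(-1)\oplus\oO^{\oplus 2}$.

Consider any pencil of quadrics in $\bP^4$ parametrized by $C$, with discriminant $\Delta$, and a point $x$ of its smooth base locus. In suitable coordinates $x=(1:0:0:0:0)$ and the pencil is
\begin{align*}
x_0(s_0x_1+s_1x_2)+\phi_s(x_1,x_2,x_3,x_4),
\end{align*}
with $\phi_s$ linear in $s$. The form on $x^{\perp}/x=\oO(-1)\oplus\oO^{\oplus2}$ is $\phi_s(s_1w,-s_0w,x_3,x_4)$. This substitution is a linear surjection from a space of dimension $20$ to one of dimension $16$. Its kernel consists of the multiples of $s_0x_1+s_1x_2$, which account for the translations of $x_0$ by linear forms in $x_1,\dots,x_4$. The remaining coordinate changes preserving the above shape up to a scalar induce exactly the automorphisms of $W$ and the scalings of the form. Hence the stack of stable unmarked conic bundles is the stack of pencils with a base point.

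Any such pencil is \'etale locally diagonal, hence \'etale locally isomorphic to $\Phi_s$. So this stack is $[X/A]$, where $A_{\ok}=\mu_2^5/\mu_2$ acts by sign changes of the diagonal coordinates. Changing the $i$-th sign exchanges the two families of planes in the four cones other than the $i$-th. Therefore $A$ acts simply transitively on the markings of a given parity, which proves the first two claims. Sections with $a=0$ are constant isotropic vectors in $\oO^{\oplus2}$ up to scalars, and these are the lines through $x$.
\end{proof}

\subsection{Modules over a quaternion order}\label{subsec:order}
Choose a point of $X(k)$, which exists by the Chevalley-Warning theorem. The even Clifford algebra $\aA$ of its conic bundle is a hereditary order on $C$, in a quaternion algebra $D$ over $F=k(C)$ whose residues are given by $\widetilde{\Delta}\to\Delta$ (cf.~\cite{AM}). By (\ref{rankone}), $D$ is a division algebra ramified exactly along $\Delta$, and $\aA$ is maximal. We set
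\begin{align*}
\gG=\aA^{\times}/\mathbb{G}_m,\quad G=\PGL_1(D),\quad G^1=\SL_1(D).
\end{align*}
All marked conic bundles are \'etale locally isomorphic, and $\gG$ is the automorphism group scheme of the chosen one. So their stack is $\Bun_{\gG}$, and $\fM$ is its neutral component.

If $S$ is $B$ or is finite over $k$, then $C\times S$ has trivial Brauer group. An object of $\Bun_{\gG}(S)$ is then a locally free right $\aA$-module $E$ of rank one on $C\times S$, up to tensoring with line bundles. Over a field, a section $\sigma$ corresponds to an exact sequence of $\aA$-modules
\begin{align}\label{LEL}
0\to L\to E\to L'\to0
\end{align}
with $L,L'$ locally free of rank two over $\oO_C$. In parabolic terms $L$ is a line subbundle, and
\begin{align}\label{degrees}
\deg\mathcal{H}om_{\aA}(L,L')=\sigma^2,\quad
\deg\mathcal{H}om_{\aA}(L',L)=-5-\sigma^2.
\end{align}
Applying this to the destabilizing section, if there is one, we get
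\begin{align}\label{End}
\dim\End(E)\le\iota(E)+1.
\end{align}
The Tamagawa number of $G$ is two~\cite{Weil}, and this gives Eichler's mass formula: for $k'=\mathbb{F}_{q'}$,
\begin{align}\label{mass}
\lvert\fM(k')\rvert=\frac12\lvert\Bun_{\gG}(k')\rvert
=\frac{q'^2\prod_{\omega\in\Delta_{k'}}(1+\eta_\omega q'^{-d_\omega})}{(1-q'^{-1})(1-q'^{-2})}.
\end{align}
Comparing with (\ref{charpoly}) and the trace formula for $X$, we find
\begin{align}\label{close}
\lvert\fM(k_v)\rvert=\lvert X(k_v)\rvert+O(1).
\end{align}

\subsection{Adelic quotients}\label{subsec:adelic}
For a closed point $z\in C$, let $O_z\subset F_z$ be the completions and $\pi_z$ a uniformizer. Let $\bA$ be the adele ring of $F$. For a finite closed subscheme $\Spec R\subset B$ we write $F_R=F\otimes_kR$ and $\bA_R=\bA\otimes_kR$. Then
\begin{align*}
\Bun_{\gG}(R)=G(F_R)\backslash G(\bA_R)/\prod_z\gG(O_z\otimes R).
\end{align*}
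Let $\nu_R$ be the probability measure on $\fM(R)$ proportional to $1/\lvert\Aut\rvert$.

The reduced norm shows that the inverse image of $\fM(R)$ in $G(\bA_R)$ is the product of $G(F_R)$, the image of $G^1(\bA_R)$, and $\prod_z\gG(O_z\otimes R)$. For $g$ in this inverse image, consider the push-forward of the Haar probability measure under
\begin{align}\label{push}
G^1(F_R)\backslash G^1(\bA_R)\to\fM(R),\quad h\mapsto hg.
\end{align}
The image of $G^1(\bA_R)$ is normal, so this push-forward is independent of $g$. Averaging over $g$ shows that it is $\nu_R$.

We use the following consequence of the Ramanujan conjecture.

\begin{thm}\emph{(\cite{Dri}, \cite{JL}, \cite{CHH})}\label{thm:gap}
Let $F'$ be a finite constant field extension of $F$, with adele ring $\bA'$. Let $y$ be a place of $F'$ outside $\Delta$, whose residue field has $Q\ge9$ elements. Suppose that $\varphi\in L^2(G^1(F')\backslash G^1(\bA'))$ has mean zero and is fixed by the principal congruence subgroup of level $\rho\ge0$ at $y$. If the largest entry of $h\in\SL_2(F'_y)$ has absolute value $Q^j$, then
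\begin{align*}
\lvert\langle h\varphi,\varphi\rangle\rvert\le Q^{3\rho-j/2}\lVert\varphi\rVert^2.
\end{align*}
\end{thm}

Indeed the representation on functions of mean zero is tempered at $y$ by~\cite{Dri}, \cite{JL}. By~\cite{CHH}, the matrix coefficient is at most $Q^{3\rho}\lVert\varphi\rVert^2$ times the Harish-Chandra function, and the latter is at most $(2j+1)Q^{-j}$.

\section{Proof of Theorem~\ref{main}}
We first count morphisms $B\to\fM$, and then deduce the theorem from an equidistribution statement, Proposition~\ref{prop:equi}. The last four subsections prove that statement.

\subsection{Counting sheaves on the ruled surface}
For a rank one locally free $\aA$-module $E$ on $C\times B$, we set
\begin{align*}
d(E)=-1-\chi(E,E),
\end{align*}
where $\chi$ is the Euler form of $\aA$-modules. It is zero if $E$ is pulled back from $C$. If $E$ comes from $x\colon B\to X$, then the two direct images of $\mathcal{E}nd_{\aA}(E)$ on $B$ are $\oO_B$ and $x^{\ast}T_X$, so $d(E)=\deg x$.

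Consider a fiber of either projection of $C\times B$, over a closed point of degree $f$. Suppose that the restriction of $E$ to it sits in a sequence (\ref{LEL}), and let $E'=\ker(E\to L')$. The restriction of $E'$ has the subobject $L'$ with quotient $L$, and $E$ is recovered from $E'$ and this subobject. Since the fiber has trivial normal bundle, adjunction gives
\begin{align}\label{elm}
d(E)-d(E')=f\cdot(\chi(L',L)-\chi(L,L')).
\end{align}
Here the Euler form is computed on the fiber, over its field of constants.

A \textit{model} at $z\in C$ is a rank one locally free $\aA$-module on $\Spec O_z\times B$ with a trivialization over $\Spec F_z\times B$. It is \textit{constant} if it is pulled back from $\Spec O_z$.

If $z\in\Delta$, every model is constant. Indeed a model is determined by its lattice at the generic point of $z\times B$. There the order is a non-commutative discrete valuation ring with the same uniformizer as $\aA\otimes O_z$.

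If $z\notin\Delta$, we regard a model $E$ as a rank two bundle by Morita equivalence, and we let $n(E)$ be the length of $H^1(E(-1))$. Its special fiber is $\oO(a)\oplus\oO(-a)$ with $a\ge0$, and it is constant if and only if $a=0$. If $a>0$, then
\begin{align*}
E'=\ker(E\to\oO(-a))
\end{align*}
is a model with $n(E')=n(E)-a$. Repeating this we reach a constant model, which we call the \textit{root} of $E$. Let $M_z$ be the set of models whose root is the trivial model. For $z\in\Delta$ it consists of the trivial model alone.

\begin{lem}\emph{(cf.~\cite{Yos}, \cite{Moz})}\label{lem:local}
For $z\notin\Delta$ we have
\begin{align*}
\sum_{E\in M_z}\xi^{n(E)}=\prod_{a\ge1}\frac{1-q_z^{2a-1}\xi^a}{1-q_z^{2a+1}\xi^a}.
\end{align*}
\end{lem}
\begin{proof}
Let $Z_a$ be the part of the sum with special fiber $\oO(a)\oplus\oO(-a)$, so $Z_0=1$. For $a>0$ such models correspond bijectively to models $E'\in M_z$ with a subbundle $\oO(-a)$ of the special fiber. The number of these subbundles in $\oO(a')\oplus\oO(-a')$ is $q_z^{2a+1}-q_z^{2a-1}$ if $a'<a$, is $q_z^{2a+1}$ if $a'=a$, and is zero otherwise. Hence
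\begin{align*}
Z_a=\xi^a\Big(q_z^{2a+1}\sum_{a'\le a}Z_{a'}-q_z^{2a-1}\sum_{a'<a}Z_{a'}\Big).
\end{align*}
So the ratio of two consecutive partial sums is the $a$-th factor of the product.
\end{proof}

Let $M(n)$ be the set of tuples $m=(m_z)_{z\in C}$ with $m_z\in M_z$ and $\sum_zn(m_z)\deg z=n$. Let $\fF_n$ be the groupoid of morphisms $B\to\fM$ with $d=4n$. For $R$ as in Subsection~\ref{subsec:adelic}, we choose $g(m)\in G(\bA_R)$ which represents the lattices $m_z|_R$, with $g(m)_z=1$ if $m_z$ is trivial.

\begin{prop}\label{prop:count}
Every morphism $B\to\fM$ maps the generic point into $X$, and belongs to $\fF_n$ for some integer $n\ge0$. We have
\begin{align*}
\lvert\fF_n\rvert=\lvert\fM(k)\rvert\cdot\lvert M(n)\rvert,\quad
\lvert M(n)\rvert=\frac{\prod_i(1-q^{-d_i})}{1-q^{-1}}\,q^{4n}\,(1+O(q^{-n/2})).
\end{align*}
For $E$ uniform in $\fF_n$, the restriction $E|_R$ has the same distribution as $hg(m)$. Here $m$ is uniform in $M(n)$, and $h$ is Haar distributed in the half of $G(F)\backslash G(\bA)$ for which $hg(m)\in\fM(R)$.
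\end{prop}
\begin{proof}
The algebra $D\otimes_Fk(C\times B)$ is a division algebra. So the conic bundle over $K$ has no section, and it is stable. In particular objects of $\fF_n$ have no non-trivial automorphisms.

For the same reason, the Harder-Narasimhan filtration of $E$ on $\Spec F\times B$ is trivial. After a twist from $B$, this restriction is $D\otimes\oO_B$. Once an isomorphism is chosen, $E$ is the same as a collection of models, almost all trivial. The root of a model is equivariant for $(D\otimes F_z)^{\times}$. Therefore the groupoid of morphisms $B\to\Bun_{\gG}$ is
\begin{align*}
G(F)\backslash\Big(G(\bA)\times\coprod_nM(n)\Big)/\prod_z\gG(O_z).
\end{align*}
By (\ref{elm}), each step towards the root lowers $d$ by $4a\deg z$, so $d=4n$ on the $n$-th piece. For a fixed $m$, half of $G(F)\backslash G(\bA)$ gives the parity of $\fM$. This proves everything except the asymptotic formula.

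The zeta function of $C\setminus\Delta$ is $Z(\xi)=\prod_i(1-\xi^{d_i})/((1-\xi)(1-q\xi))$. By Lemma~\ref{lem:local},
\begin{align*}
\sum_n\lvert M(n)\rvert\xi^n=\prod_{a\ge1}\frac{Z(q^{2a+1}\xi^a)}{Z(q^{2a-1}\xi^a)}.
\end{align*}
The only pole in $\lvert\xi\rvert<q^{-3}$ is the simple pole of $Z(q^3\xi)$ at $\xi=q^{-4}$. At this point the product of the other factors telescopes to $1$, and the formula follows.
\end{proof}

\subsection{Removing unstable fibers}
Let $\mu_{n,R}$ be the distribution of $E|_R\in\fM(R)$ for $E$ uniform in $\fF_n$. We write $\lVert\cdot\rVert$ for the total variation norm.

\begin{prop}\label{prop:equi}
(i) For a fixed $R$, we have $\lVert\mu_{n,R}-\nu_R\rVert\to0$ as $n\to\infty$.

(ii) If $R=k_v$ has degree $e$ and $n\ge q^{e/2}/2$, then $\lVert\mu_{n,R}-\nu_R\rVert=O(e^{-1/2})$.
\end{prop}

We prove this in Subsections~\ref{subsec:i} and~\ref{subsec:ii}. It implies the following tail estimate.

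\begin{lem}\label{lem:tail}
The number of $E\in\fF_n$ which are unstable at some $v\in B$ with $\deg v>e_0$ is $O(q^{4n}(e_0^{-1/2}+n^{-1}))$.
\end{lem}
\begin{proof}
We use Langton's modification~\cite{Lan}. Suppose that $E|_v$ has $\iota\ge1$, and put $e=\deg v$. Let $E'$ be the modification along $C\times v$ given by the destabilizing section. It is again a morphism $B\to\fM$. By (\ref{degrees}) and (\ref{elm}),
\begin{align*}
d(E')=d(E)-(2\iota-1)e,
\end{align*}
and $E$ is determined by $E'$ and a section of $E'|_v$ with self-intersection $\iota-3$. Such sections lie in at most $2^5$ linear systems, each of dimension at most $\max(0,\iota-2)$. So the contribution of $\iota\ge2$ is
\begin{align*}
\ll\sum_{\deg v>e_0}\sum_{\iota\ge2}q_v^{\iota-2}q^{4n}q_v^{1-2\iota}\ll q^{4n-2e_0}.
\end{align*}

Call $v$ \textit{special} for $E'$ if $E'|_v$ is unstable or lies on a line of $X_{\ok}$. By Lemma~\ref{lem:moduli}, the contribution of $\iota=1$ is at most $2^5$ times the number of pairs $(v,E')$ with $e=\deg v>e_0$, $d(E')=4n-e$ and $v$ special for $E'$. We may assume that $n$ is large.

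Suppose that $e\le2\log_qn$. By (\ref{close}), the special objects have $\nu_{k_v}$-measure $O(q_v^{-1})$. Since $n-e/4\ge q^{e/2}/2$, Proposition~\ref{prop:equi} (ii) bounds the number of pairs by a constant times
\begin{align*}
\sum_{e>e_0}\frac{q^e}{e}\cdot q^{4n-e}\cdot e^{-1/2}\ll q^{4n}e_0^{-1/2}.
\end{align*}

For larger $e$, we claim that each $E'$ has at most $20n$ special points. Since $d\ge0$, repeated modifications turn $E'$ into a morphism $x\colon B\to X$ of degree at most $4n$. Each step lowers $d$, so $E'$ has at most $4n$ unstable points. The image of $x$ does not lie in a line of $X_{\ok}$. Otherwise it would lie in all the conjugates of that line. There are at least four of them since $\Pic(X)=\mathbb{Z}K_X$, while at most two lines pass through a point. The sum of the sixteen lines is in $\lvert-4K_X\rvert$, so $x$ meets it at no more than $16n$ points of $B$. This proves the claim. Hence the pairs with $e>2\log_qn$ number $\ll\sum_e nq^{4n-e}\ll q^{4n}/n$.
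\end{proof}

\subsection{The leading constant}
\begin{proof}[Proof of Theorem~\ref{main}]
Fix $R$ and a point of $X(R)$. We apply Proposition~\ref{prop:equi} (i) to the union of $\Spec R$ and all the closed points of degree at most $e_0$. Then we let $e_0\to\infty$, using Lemma~\ref{lem:tail}. Both $X$ and $\fM$ are smooth of dimension two, so $\lvert X(R)\rvert/\lvert\fM(R)\rvert$ depends only on the support of $R$. We find that the proportion of elements of $\fF_n$ which lie in $\Mor_n$ and restrict to the given point tends to
\begin{align*}
\frac{1}{\lvert X(R)\rvert}\prod_{v\in B}\frac{\lvert X(k_v)\rvert}{\lvert\fM(k_v)\rvert}.
\end{align*}
The product converges to a positive number by (\ref{close}). This proves the equidistribution.

Let $c(\fM)$ be the expression (\ref{cX}) with $X(k_v)$ replaced by $\fM(k_v)$. It remains to show that $\lvert\fF_n\rvert\sim c(\fM)q^{4n}$. Let $P$ be the permutation representation on $\Delta(\ok)$ modulo the constants. By (\ref{charpoly}) and (\ref{mass}), the Euler factor of $c(\fM)$ at $v$ is $\det(1-q_v^{-2}\Fr^{\deg v}|P)$. The product of these factors over $B=\bP^1$ is $\det(1-q^{-2}\Fr|P)\det(1-q^{-1}\Fr|P)$. Hence
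\begin{align*}
c(\fM)&=\frac{q^2}{(1-q^{-1})\prod_i(1+q^{-d_i})}\cdot
\frac{\prod_i(1-q^{-2d_i})(1-q^{-d_i})}{(1-q^{-2})(1-q^{-1})}\\
&=\lvert\fM(k)\rvert\cdot\frac{\prod_i(1-q^{-d_i})}{1-q^{-1}}.
\end{align*}
This is the constant in Proposition~\ref{prop:count}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Peyre}]
For the standard height, the limit is $c(X)/(4\log q)$. The Tamagawa number $\tau$ is the product of $q^2$, the residue at $s=1$ of the Artin $L$-function of $\Lambda$ over $K$, and the Euler product in (\ref{cX}). The $L$-function is
\begin{align*}
\det(1-q^{-s}\Fr|\Lambda)^{-1}\det(1-q^{1-s}\Fr|\Lambda)^{-1},
\end{align*}
so (\ref{charpoly}) gives $\tau=c(X)/(2^r\log q)$. We have $H^1(k,\Lambda)=K_X^{\perp}/(1-\Fr)\Lambda$. The subgroup $(1-\Fr)K_X^{\perp}$ has index $2^r$ in $K_X^{\perp}$, and index $[\Lambda:\mathbb{Z}K_X\oplus K_X^{\perp}]=4$ in $(1-\Fr)\Lambda$. So $\lvert H^1(k,\Lambda)\rvert=2^{r-2}$, as required.

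In general $\Ht/\Ht'$ extends to a continuous function on the adelic points, and it is the ratio of the two Tamagawa measures. The standard Tamagawa measure is uniform on each $X(R)$, so the general case follows from the equidistribution.
\end{proof}

\subsection{Periodic measures}\label{subsec:periodic}
We now prepare the proof of Proposition~\ref{prop:equi}. We call $z$ \textit{simple} for $m$ if $n(m_z)=1$. In this case there is an isomorphism
\begin{align}\label{simple}
j_z\colon B_{k_z}\stackrel{\cong}{\to}\bP(k_z^{\oplus2})
\end{align}
such that, up to a scalar, $m_z$ is the sheaf of sections of the trivial model whose reduction lies in the line $j_z$.

\begin{lem}\label{lem:primes}
Let $n$ be large and let $m$ be uniform in $M(n)$. The probability that $m_z$ is non-trivial is $O(q_z^{-1})$. If $\pP$ is a set of points of $C\setminus\Delta$ of degree at most $\sqrt n$, and $s(\pP)=\sum_{z\in\pP}q_z^{-1}$, then the probability that no $z\in\pP$ is simple is $O(1/s(\pP))$.
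\end{lem}
\begin{proof}
The series in Lemma~\ref{lem:local} takes the value $(1-q_z^{-1})^{-1}$ at $\xi=q_z^{-4}$. With Proposition~\ref{prop:count} this gives the first claim. The coefficient of $\xi$ is $q_z^3-q_z$. So $z\in\pP$ is simple with probability $q_z^{-1}+O(q_z^{-2})$, and distinct $z,z'\in\pP$ are both simple with probability at most $q_z^{-1}q_{z'}^{-1}(1+O(q^{-n/4}))$. Since $s(\pP)=O(\log n)$, the number of simple points in $\pP$ has mean $s(\pP)+O(1)$ and variance $O(s(\pP)+1)$. We conclude by Chebyshev's inequality.
\end{proof}

Let $e=\dim_kR$. An integer is \textit{admissible} if it is prime to the degree of every point of $\Spec R$. We take an admissible $b>e$, larger than a sufficiently large constant depending only on $X$, and a point $y\in C$ of degree $b$. We set
\begin{align*}
Q=q^b,\quad\pi=\pi_y,\quad\fo=O_y\otimes R,\quad H=\SL_2(F_y),
\end{align*}
\begin{align*}
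\Omega=G(F_R)\backslash G(\bA_R)/\prod_{z\neq y}\gG(O_z\otimes R).
\end{align*}
The group $\PGL_2(F_y\otimes R)$ acts on $\Omega$ from the right, and matrices act through their images in it. Let $U_\rho\subset\PGL_2(\fo)$ be the kernel of reduction modulo $\pi^\rho$. We call its orbits \textit{cells of level $\rho$}. The cells of level zero are the isomorphism classes in $\Bun_{\gG}(R)$.

For $x\in\Omega$ and $v\in\Spec R$, let $\iota_v(x)$ be the invariant $\iota$ of the fiber at $v$, and let $\iota(x)=\max_v\iota_v(x)$. By (\ref{End}) and (\ref{mass}), for $\rho\ge1$ we have
\begin{align}\label{aut}
&\lvert\Aut(x)\rvert\le Q^{O(e\rho)}\ \text{ if }\iota(x)\le12b\rho,\\
\label{cells}
&\lvert\{\text{cells of level }\rho\text{ with }\iota\le12b\rho\}\rvert\le Q^{O(e\rho)}.
\end{align}

\begin{defi}
Suppose that $m_y$ is trivial. A periodic measure of type $m$ is the push-forward of the Haar probability measure on the compact space $G^1(F)\backslash G^1(\bA)$ under
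\begin{align*}
h\mapsto hh_0g(m)\in\Omega,
\end{align*}
for some $h_0\in G(\bA)$ whose component at $y$ is $1$.
\end{defi}

A periodic measure is $H$-invariant. By weak approximation for $F^{\times}$, every $G^1(\bA)$-orbit in $G(F)\backslash G(\bA)$ contains such an $h_0$. So in Proposition~\ref{prop:count}, the distribution of $hg(m)$ for a fixed $m$ with $m_y$ trivial is an average of images of periodic measures of type $m$ lying over $\fM(R)$.

The next lemma is an instance of the method of Eskin and Margulis~\cite{EM}.

\begin{lem}\label{lem:tight}
A periodic measure $\mu$ satisfies $\mu(\iota>12b\rho)\le2eQ^{-2\rho}$ for $\rho\ge1$.
\end{lem}
\begin{proof}
Put $a_j=\diag(\pi^j,\pi^{-j})\in H$, and fix $v\in\Spec R$. Since $b$ is admissible, there is a single point of $C_{k_v}$ over $y$. The passage from $x$ to $x\kappa a_1$, for $\kappa\in\SL_2(O_y)$, consists of two elementary transformations at this point, the second not inverse to the first. So $\iota_v$ increases by at most $2b$.

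For $\kappa$ Haar distributed, the first center is uniform among $Q+1$ points of the fiber. Suppose that $\iota_v(x)>2b$. The destabilizing section contains at most one of these points. If it misses the first center, then it also misses the second, and $\iota_v$ drops by $2b$. Hence $\psi=Q^{\iota_v/(4b)}$ satisfies, for all $x$,
\begin{align*}
\int\psi(x\kappa a_1)\,d\kappa\le2Q^{-1/2}\psi(x)+Q\le\tfrac12\psi(x)+Q.
\end{align*}
As $\mu$ is $H$-invariant with compact support, we get $\int\psi\,d\mu\le2Q$. Now use Markov's inequality and sum over $v$.
\end{proof}

For a signed measure on $\Omega$, let $\lVert\cdot\rVert_\rho$ be the total variation of its image in $\Omega/U_\rho$. Let $\mu$ be any $H$-invariant probability measure. For $h\in U_0$ and $c\in\fo$ we set
\begin{align*}
\delta_\rho(h)=\lVert\mu h-\mu\rVert_\rho,\quad
u(c)=\begin{pmatrix}1&c\\0&1\end{pmatrix},\quad
\epsilon_\rho(c)=\delta_\rho(u(c)).
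\end{align*}
The function $\delta_\rho$ is symmetric and subadditive, and it vanishes on $U_\rho$ and on $\SL_2(O_y)$. For a real number $N\ge1$ we put
\begin{align*}
V(N)=\{c\in\fo:\epsilon_{\lfloor N\rfloor}(c)\le Q^{-N}\}.
\end{align*}
These sets decrease with $N$ and contain $O_y$. An $O_y$-subalgebra $\fo'\subset\fo$ is semilocal, so every element of $\SL_2(\fo')$ is a product of four elementary matrices. Hence for an integer $N$,
\begin{align}\label{four}
\fo'\subset V(N)\ \Longrightarrow\ \delta_N(h)\le4Q^{-N}\text{ for all }h\in\SL_2(\fo').
\end{align}

\begin{lem}\label{lem:rules}
For $c,c'\in\fo$ and $j\ge0$ we have
\begin{align*}
\epsilon_\rho(c)\le\epsilon_{\rho+2j}(\pi^{2j}c),\quad
\epsilon_\rho(cc')\le4\epsilon_{3\rho}(c)+4\epsilon_{3\rho}(c').
\end{align*}
\end{lem}
\begin{proof}
We have $\mu a_j=\mu$ and $a_jU_\rho a_j^{-1}\supset U_{\rho+2j}$. So $\delta_\rho(a_j^{-1}ha_j)\le\delta_{\rho+2j}(h)$ whenever both sides are defined, and the first inequality follows. Next take
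\begin{align*}
h=u(c)\begin{pmatrix}1&0\\ \pi^{2\rho}&1\end{pmatrix}u(-c),\quad
a_\rho^{-1}ha_\rho=\begin{pmatrix}1+\pi^{2\rho}c&-c^2\\ \pi^{4\rho}&1-\pi^{2\rho}c\end{pmatrix}.
\end{align*}
This gives $\epsilon_\rho(c^2)\le\delta_{3\rho}(h)\le2\epsilon_{3\rho}(c)$. Finally $4cc'=(c+c')^2-(c-c')^2$, and conjugation by $\diag(2,1/2)$ removes the factor $4$.
\end{proof}

\subsection{Extra invariance from a simple point}
We call an $O_y$-subalgebra $\fo'\subset\fo$ \textit{saturated} if $\fo/\fo'$ is torsion free.

\begin{prop}\label{prop:extra}
Let $\mu$ be a periodic measure of type $m$. Let $z$ be simple for $m$, of admissible degree $f\ge b^5$, and put $\rho=\lfloor f/b^5\rfloor$. If $\fo'\subsetneq\fo$ is a saturated subalgebra contained in $V(11f)$, then there is $c\in V(\rho)$ with $c\notin\fo'+\pi^2\fo$.
\end{prop}
\begin{proof}
Put $H'=\SL_2(\fo')$.

\textit{Step 1: generic points.} For an integer $T$ let $I_T=\pi^{-T}(1+\pi^\rho O_y)$, and let $\mu_{x,T}$ be the distribution of $xu(\tau)$ for $\tau$ uniform in $I_T$. We call $x$ \textit{generic} if
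\begin{align*}
\lVert\mu_{x,T}-\mu\rVert_\rho\le\tfrac12Q^{-\rho}\quad\text{for all }b^2\rho\le T\le5f.
\end{align*}
The generic points form a union of cells of level $11f$.

Apply Theorem~\ref{thm:gap} to the indicator function of a cell of level $\rho$, minus its mean. For $x$ distributed by $\mu$, the variance of the $\mu_{x,T}$-mass of the cell is then at most $2Q^{3\rho-(T-\rho)/2}$. Using (\ref{cells}), and Lemma~\ref{lem:tight} for the remaining cells, we obtain
\begin{align*}
\int\lVert\mu_{x,T}-\mu\rVert_\rho\,d\mu(x)\le4eQ^{-2\rho}+Q^{O(e\rho)-T/4}\le5eQ^{-2\rho}
\end{align*}
for $T\ge b^2\rho$. Here we used that $b>e$ is large. So the non-generic points have measure at most $50efQ^{-\rho}\le100b^6\rho\,q^{-b\rho}<1/200$.

We call $x$ \textit{good} if $\iota(x)\le12b$ and $xh$ is generic for a proportion at least $9/10$ of $h\in H'$. By (\ref{four}), Fubini's theorem and Lemma~\ref{lem:tight}, the good points have measure at least $4/5$.

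\textit{Step 2: the closing lemma.} We show that there are good points $x_1,x_2$ with
\begin{align}\label{pair}
x_2=x_1w,\quad w\in U_{2b^2\rho},\quad w\notin U_{5f}H'.
\end{align}
Let $g=h_0g(m)$ define $\mu$. For $\kappa\in\SL_2(O_z)$ put $g_\kappa=h_0\kappa g(m)$; it defines the same measure $\mu$. Let $g^0=h_0g(m^0)$, where $m^0$ is obtained from $m$ by making $m_z$ trivial. By Fubini's theorem, and Lemma~\ref{lem:tight} for $m^0$, there is $h\in G^1(\bA)$ such that $\iota(hg^0)\le12b$ and $x_\kappa=hg_\kappa$ is good for at least half of the $\kappa$.

The point $x_\kappa$ depends only on the image of $\kappa$ in $\SL_2(k_z)$. If $E^0\subset D\otimes R$ is a module given by $hg^0$, then $x_\kappa$ gives the submodule $E_\kappa\subset E^0$ defined at $z$ by the line $\kappa j_z|_R$, in the notation of (\ref{simple}). By (\ref{cells}) there is a subset $\Sigma\subset\SL_2(k_z)$ of density at least
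\begin{align}\label{density}
Q^{-O(eb^2\rho)}\ge q^{-O(f/b)}
\end{align}
such that the $x_\kappa$ with $\kappa\in\Sigma$ are good and lie in one cell of level $2b^2\rho$.

Suppose that (\ref{pair}) never holds, and take $\kappa_1,\dots,\kappa_4\in\Sigma$. Then there are $\gamma,\gamma'\in(D\otimes R)^{\times}$ with
\begin{align*}
\gamma E_{\kappa_1}=E_{\kappa_2},\quad\gamma'E_{\kappa_3}=E_{\kappa_4},
\end{align*}
whose images in $\PGL_2(F_y\otimes R)$, in the frame $h_y$, lie in $U_{5f}H'$. (The equalities hold at first up to line bundles of degree zero on $C\times\Spec R$. These are trivial, so we can rescale $\gamma$ and $\gamma'$.) Both are endomorphisms of $E^0$ with at most a simple pole at $z$.

Fix an embedding $k_y\subset\ok$. Over an algebraic closure of $\ok(\!(\pi)\!)$, the proper subalgebra $\fo'$ fails to separate either two points or a tangent vector of $\Spec R$. As $\Spec R\subset B$, these are defined over $\ok$. So there are distinct $k$-algebra homomorphisms
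\begin{align*}
\alpha,\beta\colon R\to\ok[\theta]/(\theta^2),\quad\alpha(R)\subset\ok,
\end{align*}
whose $O_y$-linear extensions agree on $\fo'$. With $\tr$ the reduced trace, consider
\begin{align*}
\Theta=\alpha(\tr\gamma\gamma')\,\beta(\tr\gamma\cdot\tr\gamma')-\beta(\tr\gamma\gamma')\,\alpha(\tr\gamma\cdot\tr\gamma').
\end{align*}
It lies in $H^0(C,\oO_C(4z))\otimes\ok[\theta]/(\theta^2)$. At $y$, each of $\gamma,\gamma'$ is congruent modulo $\pi^{5f}$ to a unit scalar times an element of $H'$. These scalars multiply the two terms of $\Theta$ by the same factor. So $\Theta$ vanishes to order at least $5f$ at a geometric point over $y$. Since $\oO_C(4z)$ has degree $4f$, we get $\Theta=0$.

We now compute the leading coefficient of $\Theta$ at a geometric point over $z$. Let $p,p'$ be vectors generating the images of the line $j_z|_R$ under $\alpha,\beta$, and write $[\ ,\ ]$ for the determinant. Since $j_z$ is an isomorphism, $[p,p']\neq0$. The reduction of $\pi_z\gamma$ kills the line defining $E_{\kappa_1}$, and has image in the line defining $E_{\kappa_2}$. So its image under $\alpha$ is a scalar multiple of $[\kappa_1p,-]\,\kappa_2p$. The same holds for $\beta$ and for $\gamma'$. If these four scalars are units, then $\Theta=0$ gives
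\begin{align}\label{cross}
&[\kappa_1p,\kappa_4p][\kappa_3p,\kappa_2p][\kappa_1p',\kappa_2p'][\kappa_3p',\kappa_4p']\\
\notag
&\qquad=[\kappa_1p',\kappa_4p'][\kappa_3p',\kappa_2p'][\kappa_1p,\kappa_2p][\kappa_3p,\kappa_4p].
\end{align}
This equation of degree eight does not hold identically on $\SL_2(\ok)^4$. To see this, take $\kappa_1=1$, take $\kappa_2$ fixing the line of $p$ but not that of $p'$, and take $\kappa_3,\kappa_4$ general. So it holds for a proportion $O(q^{-f})$ of $\SL_2(k_z)^4$.

Suppose that one of the scalars, say for $\gamma$, is not a unit. Let $v$ be the corresponding point of $\Spec R$. Since $f$ is admissible, $k_z\otimes k_v$ is a field, so $\gamma|_v$ has no pole at $z$. It is therefore an automorphism of $E^0|_v$, and it maps the line defining $E_{\kappa_1}|_v$ to the line defining $E_{\kappa_2}|_v$. For a given automorphism and a given $\kappa_1$, this happens for a proportion $O(q^{-f})$ of the $\kappa_2$. By (\ref{aut}) we conclude that $\Sigma^4$ has density at most $Q^{O(e)}q^{-f}$. This contradicts (\ref{density}), as $f\ge b^5$ and $b$ is large.

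\textit{Step 3: polynomial drift.} Take $x_1,x_2,w$ as in (\ref{pair}), and let $\lambda$ be maximal with $w\in U_\lambda H'$. Then $2b^2\rho\le\lambda<5f$, and
\begin{align*}
w=(1+\pi^\lambda\mathbf{r})h',\quad h'\in H',\quad\mathbf{r}\in\mathfrak{sl}_2(\fo),\quad
\mathbf{r}\notin\mathfrak{sl}_2(\fo'+\pi\fo).
\end{align*}
For $h\in H'$, put $\mathbf{r}_h=h^{-1}\mathbf{r}h$. Some $k_y$-linear functional on $\fo/(\fo'+\pi\fo)$ sends $\mathbf{r}_h$ to a non-zero element of $\mathfrak{sl}_2(k_y)$, which has at most two eigenlines. So in each coset $h\SL_2(O_y)$, the lower left entry of $\mathbf{r}_h$ lies in $\fo'+\pi\fo$ with probability at most $2/(Q+1)$. Hence we can choose $h$ such that this entry $c_0$ is not in $\fo'+\pi\fo$, and both
\begin{align*}
x=x_1h,\quad x'=x_2h'^{-1}h=x(1+\pi^\lambda\mathbf{r}_h)
\end{align*}
are generic. Put $T=\lfloor\lambda/2\rfloor$ and $c=-\pi^{\lambda-2T}c_0$. For $\tau\in I_T$ we have
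\begin{align*}
u(-\tau)(1+\pi^\lambda\mathbf{r}_h)u(\tau)\equiv u(-\tau^2\pi^\lambda c_0)\equiv u(c)\pmod{\pi^\rho}.
\end{align*}
So $\mu_{x',T}$ and $\mu_{x,T}\,u(c)$ agree at level $\rho$, and genericity gives $\epsilon_\rho(c)\le Q^{-\rho}$. Since $\fo'$ is saturated, $c\notin\fo'+\pi^2\fo$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:equi} (i)}\label{subsec:i}
Fix $R$ and $y$. The sum of $q_z^{-1}$ over the points of admissible degree diverges. So we can choose finite sets $\pP_1,\pP_2,\dots$ of such points, where the degrees in $\pP_j$ are at least $jb^5$ and $s(\pP_j)\ge2^jQ$. Consider the condition
\begin{align}\label{condJ}
m_y\text{ is trivial, and each of }\pP_1,\dots,\pP_J\text{ contains a simple point for }m.
\end{align}
For a fixed $J$ and large $n$, it fails with probability $O(1/Q)$ by Lemma~\ref{lem:primes}. We may take $Q$ arbitrarily large. So it is enough to prove the following: if $\mu_J$ are periodic measures over $\fM(R)$ whose types satisfy (\ref{condJ}), then their images in $\fM(R)$ tend to $\nu_R$ as $J\to\infty$.

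By Lemma~\ref{lem:tight} and (\ref{cells}), we may pass to a subsequence and assume that $\mu_J$ converges to an $H$-invariant probability measure $\mu$ in every $\lVert\cdot\rVert_\rho$. Let
\begin{align*}
\fo'=\{c\in\fo:\mu\,u(c)=\mu\}.
\end{align*}
This is a saturated $O_y$-subalgebra by Lemma~\ref{lem:rules}.

Suppose that $\fo'\neq\fo$, and fix $j$. For large $J$, the inclusion $\fo'\subset V(11f)$ holds for $\mu_J$ and all the degrees $f$ occurring in $\pP_j$. Proposition~\ref{prop:extra} then gives $c_j\notin\fo'+\pi^2\fo$ with $\lVert\mu_Ju(c_j)-\mu_J\rVert_j\le Q^{-j}$. Taking $J$ large enough, we get $\lVert\mu\,u(c_j)-\mu\rVert_j\le2Q^{-j}$. A limit point of the $c_j$ lies in $\fo'$, but not in the open set $\fo'+\pi^2\fo$. This is absurd.

Hence $\fo'=\fo$, and $\mu$ is invariant under the group $\SL_2(F_y\otimes R)$ generated by $H$ and $u(\fo)$. By strong approximation~\cite{Pra}\footnote{For non-reduced $R$, we also use that the kernel of reduction to $R_{\rm red}$ is a successive extension of vector groups.}, the orbits of this group in $\Omega$ are the images of the $G^1(\bA_R)$-orbits. Finitely many of them lie over $\fM(R)$, and $\mu$ is a convex combination of their Haar measures. Each of these maps to $\nu_R$ by (\ref{push}). \qed

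\subsection{Proof of Proposition~\ref{prop:equi} (ii)}\label{subsec:ii}
Let $R=k_v$. We may assume that $e$ is large, and we take
\begin{align*}
b=e+1,\quad\ell=\lfloor\log_2e\rfloor,\quad\Gamma=b^{10\ell}.
\end{align*}
For an intermediate field $k\subset k'\subset R$ we write $\fo_{k'}=O_y\otimes k'$. The fields between $k_y$ and $k_y\otimes R$ are exactly the $k_y\otimes k'$.

\begin{lem}\label{lem:step}
Let $\mu$ be a periodic measure whose type has a simple point of admissible degree $f\ge\Gamma$. If $k'\neq R$ and $\fo_{k'}\subset V(11f)$, then $\fo_{k''}\subset V(11f/\Gamma)$ for some $k''\supsetneq k'$.
\end{lem}
\begin{proof}
Take $c\in V(\rho)$ from Proposition~\ref{prop:extra}. By Lemma~\ref{lem:rules} we have $V(N)\cdot V(N)\subset V(N/3)$ for $N\ge3$. Multiplying in pairs, we see that a product of at most $e$ elements of $V(\rho)$ lies in $V(\rho/(3e^2))$. Hence
\begin{align}\label{poly}
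\sum_{i<e}\fo_{k'}c^i\subset V(N),\quad N=\rho/(6e^2).
\end{align}

Expand $c$ as a power series in $\pi$ with coefficients in $k_y\otimes R$. Let $k_y\otimes k(\lambda)$ be the field generated over $k_y\otimes k'$ by the first $\lambda$ coefficients. Then $k(2)\neq k'$. Put
\begin{align*}
\lambda_j=(2e+1)^j\lfloor N/(2e+1)^\ell\rfloor,\quad0\le j\le\ell.
\end{align*}
We have $\lambda_0\ge f/(24b^{7+2\ell})\ge11f/\Gamma$ and $\lambda_\ell\le N$. Since $2^{\ell+1}>e$, there is $j<\ell$ with $k(\lambda_j)=k(\lambda_{j+1})$. Call this field $k''$, and put $\lambda=\lambda_j$.

Let $c''\in\fo_{k''}$ be the truncation of $c$ modulo $\pi^{(2e+1)\lambda}$. Its first $\lambda$ coefficients generate $k_y\otimes k''$ over $k_y\otimes k'$. So its images under distinct elements of $\mathrm{Gal}(k''/k')$ differ by elements of valuation less than $\lambda$. By Lagrange interpolation, every $a\in\fo_{k''}$ satisfies $\pi^{2e\lambda}a=\phi(c'')$ for a polynomial $\phi$ over $\fo_{k'}$ of degree less than $e$. Then $\pi^{2e\lambda}a\equiv\phi(c)$ modulo $\pi^{(2e+1)\lambda}$. By Lemma~\ref{lem:rules} and (\ref{poly}),
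\begin{align*}
\epsilon_\lambda(a)\le\epsilon_{(2e+1)\lambda}(\phi(c))\le Q^{-N}\le Q^{-\lambda}.
\end{align*}
Thus $\fo_{k''}\subset V(\lambda)\subset V(11f/\Gamma)$.
\end{proof}

Put $J=n^{1/(4\ell)}$. Since $n\ge q^{e/2}/2$, we have $\log J\gg e/\log e$, and so $J\ge\Gamma^2$. For $1\le i\le\ell$, let $\pP_i$ be the set of points whose degree is prime to $e$ and lies in $[J^{2i-1},J^{2i}]$. The integers prime to $e$ have density $\gg1/\log e$, so $s(\pP_i)\gg e/(\log e)^2$. By Lemma~\ref{lem:primes}, outside a set of probability
\begin{align}\label{bad}
O(Q^{-1}+(\log e)^3/e),
\end{align}
the model $m_y$ is trivial and every $\pP_i$ contains a simple point.

Let $\mu$ be a periodic measure over $\fM(R)$ of such a type. We have simple points of degrees $f_1>\dots>f_\ell$, with $f_i\ge\Gamma f_{i+1}$ and $f_\ell\ge\Gamma^2$. We start from $k'=k$ and apply Lemma~\ref{lem:step} to these points in order. The degree of $k'$ at least doubles at each step, so we reach $R$ in at most $\ell$ steps. Therefore
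\begin{align*}
\fo\subset V(11\Gamma)\subset V(2b^2).
\end{align*}

Consider the Hecke operator on functions on $\fM(R)$ given by
\begin{align*}
\tT\varphi(x)=\int_{\SL_2(\fo)}\varphi(x\kappa a_{b^2})\,d\kappa.
\end{align*}
Suppose that $\lvert\varphi\rvert\le1$ and $\int\varphi\,d\nu_R=0$. The measure $\mu$ is invariant under $a_{b^2}$, so (\ref{four}) gives
\begin{align*}
\Big\lvert\int\varphi\,d\mu-\int\tT\varphi\,d\mu\Big\rvert\le4Q^{-2b^2}.
\end{align*}
The operator $\tT$ is self-adjoint on $L^2(\nu_R)$. By (\ref{push}) and Theorem~\ref{thm:gap} for $F'=F_R$, the norm of $\tT\varphi$ in this space is at most $Q^{-b^2/2}$. A point with $\iota\le12b$ has $\nu_R$-mass at least $Q^{-O(e)}$, by (\ref{mass}) and (\ref{aut}). So $\lvert\tT\varphi\rvert\le Q^{O(e)-b^2/2}$ at such points, and the other points have $\mu$-mass at most $2eQ^{-2}$ by Lemma~\ref{lem:tight}.

It follows that the image of $\mu$ in $\fM(R)$ is within $O(1/Q)$ of $\nu_R$ in total variation. Averaging over $m$ and $h_0$, and adding (\ref{bad}), we obtain $\lVert\mu_{n,R}-\nu_R\rVert=O(e^{-1/2})$. \qed

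\begin{thebibliography}{DLTT}

\bibitem[AM]{AM} M.~Artin and D.~Mumford, \emph{Some elementary examples of unirational varieties which are not rational}, Proc. London Math. Soc. \textbf{25} (1972).

\bibitem[BM]{BM} V.~Batyrev and Y.~Manin, \emph{Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques}, Math. Ann. \textbf{286} (1990).

\bibitem[Bou]{Bou} D.~Bourqui, \emph{Fonction z\^eta des hauteurs des vari\'et\'es toriques non d\'eploy\'ees}, Mem. Amer. Math. Soc. \textbf{211} (2011).

\bibitem[BB]{BB} R.~de la Bret\`eche and T.~Browning, \emph{Manin's conjecture for quartic del Pezzo surfaces with a conic fibration}, Duke Math. J. \textbf{160} (2011).

\bibitem[Cas]{Cas} C.~Casagrande, \emph{Rank 2 quasiparabolic vector bundles on $\bP^1$ and the variety of linear subspaces contained in two odd-dimensional quadrics}, Math. Z. \textbf{280} (2015).

\bibitem[Cat]{Cat} A.-M.~Castravet, \emph{Rational families of vector bundles on curves}, Internat. J. Math. \textbf{15} (2004).

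\bibitem[CHH]{CHH} M.~Cowling, U.~Haagerup and R.~Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988).

\bibitem[DLTT]{DLTT} R.~Das, B.~Lehmann, S.~Tanimoto and P.~Tosteson, \emph{Homological stability and Manin's conjecture for rational curves on quartic del Pezzo surfaces}, with an appendix by W.~Sawin and M.~Shusterman, arXiv:2506.17071.

\bibitem[Dri]{Dri} V.~Drinfeld, \emph{Proof of the Petersson conjecture for $\mathrm{GL}(2)$ over a global field of characteristic $p$}, Funct. Anal. Appl. \textbf{22} (1988).

\bibitem[EG]{EG} M.~Einsiedler and A.~Ghosh, \emph{Rigidity of measures invariant under semisimple groups in positive characteristic}, Proc. London Math. Soc. \textbf{100} (2010).

\bibitem[EMV]{EMV} M.~Einsiedler, G.~Margulis and A.~Venkatesh, \emph{Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. \textbf{177} (2009).

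\bibitem[EM]{EM} A.~Eskin and G.~Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, Random walks and geometry, de Gruyter, 2004.

\bibitem[FMT]{FMT} J.~Franke, Y.~Manin and Y.~Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. \textbf{95} (1989).

\bibitem[GH]{GH} J.~Glas and L.~Hochfilzer, \emph{Rational points on del Pezzo surfaces of low degree}, arXiv:2401.04759.

\bibitem[HH]{HH} B.~Hassett and A.~Hernandez, \emph{Moduli of conic surfaces over the line}, arXiv:2607.16006.

\bibitem[JL]{JL} H.~Jacquet and R.~Langlands, \emph{Automorphic forms on $\mathrm{GL}(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem[Kuz]{Kuz} A.~Kuznetsov, \emph{Quadric bundles and hyperbolic equivalence}, Geom. Topol. \textbf{28} (2024).

\bibitem[Lan]{Lan} S.~Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. \textbf{101} (1975).

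\bibitem[LG]{LG} \emph{On the linear growth conjecture for del Pezzo fibrations}, preprint, arXiv:2612.11080.

\bibitem[MT]{MT} A.~Mohammadi and N.~Tamam, \emph{Property $(\tau)$ in positive characteristic}, arXiv:2202.03470.

\bibitem[Moz]{Moz} S.~Mozgovoy, \emph{Invariants of moduli spaces of stable sheaves on ruled surfaces}, arXiv:1302.4134.

\bibitem[Pey1]{Pey1} E.~Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. \textbf{79} (1995).

\bibitem[Pey2]{Pey2} E.~Peyre, \emph{Points de hauteur born\'ee sur les vari\'et\'es de drapeaux en caract\'eristique finie}, Acta Arith. \textbf{152} (2012).

\bibitem[Pra]{Pra} G.~Prasad, \emph{Strong approximation for semi-simple groups over function fields}, Ann. of Math. \textbf{105} (1977).

\bibitem[Reid]{Reid} M.~Reid, \emph{The complete intersection of two or more quadrics}, Ph.D. thesis, Cambridge, 1972.

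\bibitem[Tan]{Tan} S.~Tanimoto, \emph{On Manin's conjecture for quartic del Pezzo fibrations}, arXiv:2608.28471.

\bibitem[Weil]{Weil} A.~Weil, \emph{Adeles and algebraic groups}, Progress in Math. 23, Birkh\"auser, 1982.

\bibitem[Yos]{Yos} K.~Yoshioka, \emph{The Betti numbers of the moduli space of stable sheaves of rank 2 on a ruled surface}, Math. Ann. \textbf{302} (1995).

\end{thebibliography}

\end{document}
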